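\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}\newtheorem{rem}[prop]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\WW}{\mathcal W}
\newcommand{\w}{\mathrm w}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title{Algebraic Morse inequalities and the canonical degree of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue in every dimension of Miyaoka's bound on the canonical degree of curves. If a canonically polarized $n$-fold is close enough to equality in the Miyaoka--Yau inequality, then $K_X\cdot C\le n(2g-2)$ for all curves outside a proper algebraic subset, with no restriction on their gonality. More generally, subvarieties satisfy volume inequalities whose constants tend to the optimal ones for ball quotients. We also obtain explicit bounds when the cotangent bundle is nef, and for all smooth complete intersections of large degree and codimension. The proofs apply algebraic Morse inequalities to first order Witt jets.
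\end{abstract}

\maketitle

By a theorem of Demailly \cite{Dem11}, proved algebraically by Cadorel \cite{Cad19,Cad26}, a complex projective manifold $X$ of general type carries many jet differentials. A jet differential vanishing on an ample divisor bounds the degree of a curve $C\subseteq X$ in terms of its geometric genus $g(C)$, unless $C$ solves the corresponding differential equation. These solutions are hard to control. The bound one expects is the following.

\begin{conj}[see \cite{Voj87,ACG12,CR16}]\label{conjV}
Let $X$ be a complex projective manifold of general type, of dimension $n$, and let $\epsilon>0$. There is an algebraic subset $Z\subsetneq X$ such that every irreducible curve $C\not\subseteq Z$ satisfies
$$K_X\cdot C\le (n+\epsilon)\,(2g(C)-2).$$
\end{conj}

The coefficient $n$ is the one in Vojta's general conjecture \cite[5.2.6]{Voj87}. Autissier, Chambert-Loir and Gasbarri \cite{ACG12} showed that it cannot be lowered in general. The coefficient $1+\epsilon$, familiar from height inequalities over function fields, concerns curves of bounded gonality only.
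\medskip

For minimal surfaces of general type with $c_1^2>c_2$, Bogomolov \cite{Bog77} proved that the curves of given genus form a bounded family. Miyaoka \cite{Miy08} made this explicit: one has $K_X\cdot C\le a\,(g-1)+b$, where $b$ depends only on the Chern numbers, and
\begin{equation}\label{eqMiy}
a=\frac{2c_1^2+\sqrt{2c_1^2(3c_2-c_1^2)}}{c_1^2-c_2}.
\end{equation}
In arbitrary dimension, a geometric Vojta inequality based on Witt jets has recently been announced by OpenAI \cite{Ope26}. We rely on the description of that work given by Guo, Hou and Xie \cite{GHX26}, who use it to prove the Green--Griffiths--Lang conjecture for surfaces.

This paper is about the coefficient of the genus. To our knowledge, no inequality between Chern numbers was known to imply Conjecture \ref{conjV} in dimension $n\geq3$, apart from the case of ball quotients. If $K_X$ is ample, put
$$\delta(X)=\frac{\big(2(n+1)c_2(X)-n\,c_1(X)^2\big)\cdot K_X^{n-2}}{K_X^n}.$$
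By Yau's theorem, $\delta(X)\geq0$, with equality exactly for ball quotients.

\begin{thm}\label{thmMY}
For each $n\geq2$, there is a constant $C_n$ with the following property. Let $X$ be a complex projective manifold of dimension $n$ with $K_X$ ample, and let
$$0<\gamma<\frac1{n+1}-C_n\,\delta(X)^{\frac1{2n}}.$$
Then there is an algebraic subset $Z\subsetneq X$ such that, for every subvariety $Y\not\subseteq Z$ of dimension $k\geq1$, with resolution $\widetilde Y$,
$$\vol(K_{\widetilde Y})\geq\big((k+1)\gamma\big)^k\,(K_X^k\cdot Y).$$
In particular, $\gamma\,K_X\cdot C\le g(C)-1$ for every irreducible curve $C\not\subseteq Z$.
\end{thm}

Since $\frac1{2n}<\frac1{n+1}$, we get the following consequence.

\begin{corintro}
For each $n\geq2$, there is $\delta_n>0$ such that Conjecture \ref{conjV} holds, even with $\epsilon=0$, for all $n$-dimensional manifolds with $K_X$ ample and $\delta(X)\le\delta_n$.
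\end{corintro}

The limit $\frac1{n+1}$ is optimal for every $k$. Indeed, arithmetic ball quotients of the simplest type contain a dense set of totally geodesic subvarieties of each dimension, and these satisfy $K_{\widetilde Y}\equiv\frac{k+1}{n+1}K_X|_{\widetilde Y}$. On a ball quotient, the theorem is an instance of the Schwarz lemma. Here nothing is assumed on curvature or on the fundamental group; in dimension two, simply connected surfaces of general type come arbitrarily close to the Miyaoka--Yau line \cite{RU15}.
\medskip

Our second result is fully explicit. For a possibly $\mathbb Q$-twisted vector bundle $G$, we write $s(G)=1/c(G^*)$ for its total Segre class.

\begin{thm}\label{thmnef}
Let $X$ be a complex projective manifold of dimension $n\geq2$, let $A$ be an ample divisor, and let $u\geq0$ be a rational number such that $G=(\OO_X\oplus\Omega_X)\langle uA\rangle$ is nef. Let $t>0$ be such that
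$$s_n(G)>2n\,(t+u)\,s_{n-1}(G)\cdot A.$$
Then there is an algebraic subset $Z\subsetneq X$ such that $\vol(K_{\widetilde Y})\geq((k+1)t)^k(A^k\cdot Y)$ for every subvariety $Y\not\subseteq Z$ of dimension $k\geq1$.
\end{thm}

\begin{corintro}
Let $c\geq2n-1$, and let $d$ be large in terms of $n$ and $c$. On \emph{every} smooth complete intersection $X\subseteq\mathbb P^{n+c}$ of $c$ hypersurfaces of degree $d$, all curves outside a proper algebraic subset satisfy $K_X\cdot C\le2n^2\,(2g(C)-2)$.
\end{corintro}

These results fall short of Conjecture \ref{conjV} for arbitrary manifolds of general type. The method is arithmetic, and gives no information on transcendental entire curves.

\subsection{First order Witt jets}
Reduce $X$ modulo a large prime $p$, and let $F$ be the Frobenius morphism. The local liftings of $F$ modulo $p^2$ form an affine bundle, whose affine functions fit in an extension
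$$0\longrightarrow\OO\longrightarrow E_X\longrightarrow F^*\Omega_X\longrightarrow0.$$
Sections of $S^mE_X$ will play the role of jet differentials.

\begin{defi}
An ample $\mathbb Q$-divisor $N$ on $X$ is \emph{admissible} if there is $m\geq1$, with $mN$ integral, such that $S^mE_X\otimes\OO(-pmN)$ has a nonzero section for general reductions of $X$ (see Section \ref{sectred}).
\end{defi}

It is important that $m$ does not depend on $p$. A single section then suffices, whatever its zero locus.

\begin{thm}\label{thmcrit}
Let $N$ be admissible, and let $0<\epsilon<1$. There is an algebraic subset $Z\subsetneq X$ such that every subvariety $Y\not\subseteq Z$ of dimension $k\geq1$ satisfies
$$\vol(K_{\widetilde Y})\geq\big((1-\epsilon)(k+1)\big)^k\,(N^k\cdot Y).$$
\end{thm}

The proof uses a natural connection on $E_X$ twice. On $X$, a Wronskian argument shows that the derivatives of a section have no common zero over a large open set. On $Y$, the connection controls the slopes of $E_Y$, and this gives the sharp factor $k+1$.

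The idea of bounding curves by means of Witt jets belongs to \cite{Ope26}. We use no result from there, but we do not claim the principle behind the zero estimate of Section \ref{sectbase} as new. The bundle $E_X$ is classical \cite{DI87,Bui96,DKRZ19}. With its connection, it is the inverse Cartier transform \cite{OV07} of the Higgs bundle $\Omega_X\oplus\OO_X$, which Langer \cite{Lan15} used to prove inequalities of Miyaoka--Yau type.

\subsection{Algebraic Morse inequalities}
To produce admissible divisors, we follow \cite{Cad19}: we pass to graded bundles, and we bound $h^0-h^1$ from below along a chain of divisors. For Theorem \ref{thmnef}, this is Siu's form of the Morse inequalities. For Theorem \ref{thmMY}, we use a complete flag of hyperplane sections, and we bound the error terms by $\delta(X)$ through a restriction theorem of Langer \cite{Lan04}.

\subsection{Organization of the paper}
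\begin{enumerate}
\item Section \ref{sectE}: we define $E_X$ and its connection, and estimate its slopes.
\item Section \ref{sectbase}: we control the common zeros of the derivatives of a section.
\item Section \ref{sectcrit}: we prove Theorem \ref{thmcrit}.
\item Section \ref{sectmorse}: we prove the Morse inequalities, and deduce Theorems \ref{thmMY} and \ref{thmnef}.
\end{enumerate}

\section{The bundle of first order Witt differentials}\label{sectE}

\subsection{Reductions}\label{sectred}
Any finite collection of complex varieties, sheaves and morphisms has a model over a finitely generated ring $\Lambda\subseteq\mathbb C$. A \emph{reduction} is a ring homomorphism $\Lambda\to W=W(\kappa)$, where $\kappa=\overline{\mathbb F}_p$. It turns a variety $X$ into a $W$-scheme $X_W$, with special fiber $X_0$. Reductions exist for all large $p$, by Hensel's lemma, since a localization of $\Lambda$ is smooth over $\mathbb Z$.

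A property holds \emph{for general reductions} if it holds for all reductions after $\Lambda$ has been replaced by a larger finitely generated ring. In particular, $p$ may be assumed larger than any given number. General reductions preserve smoothness, integrality, very ampleness, exact sequences of vector bundles, any finite number of cohomology groups, and slope semistability. They also preserve upper bounds on the degrees of the subbundles of a given vector bundle on a curve, by properness of Quot schemes.

\emph{The constants implied by $O(\cdot)$ never depend on the reduction.}

\subsection{Definition and connection}
Let $X$ be smooth. We let $E_X$ be the $\OO_{X_0}$-module generated by a symbol $\one$ and by symbols $\w(a)$, for $a\in\OO_{X_W}$, with the relations
\begin{gather*}
\w(ab)=a^p\w(b)+b^p\w(a),\qquad \w(a+b)=\w(a)+\w(b)+\frac{a^p+b^p-(a+b)^p}{p}\,\one,\\
\w(c)=\frac{\phi(c)-c^p}{p}\,\one\qquad(c\in W),
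\end{gather*}
where $\phi$ is the Frobenius automorphism of $W$. There is an exact sequence
\begin{equation}\label{eqext}
0\longrightarrow\OO_{X_0}\cdot\one\longrightarrow E_X\longrightarrow F^*\Omega_{X_0}\longrightarrow0,
\end{equation}
in which $\w(a)$ maps to $F^*da$ (see \cite{DKRZ19}). Hence $S^mE_X$ has a filtration with graded bundle $F^*S^m(\OO\oplus\Omega_{X_0})$.

The formulas
$$\nabla\one=0,\qquad\nabla\w(a)=-a^{p-1}da\otimes\one$$
respect the three relations. They define a connection on $E_X$, which induces the canonical connection on $F^*\Omega_{X_0}$. A morphism $f:Y_W\to X_W$ gives a horizontal map $f^*E_X\to E_Y$ sending $\one$ to $\one$.

Let $x_1,\dots,x_n$ be \'etale coordinates on an open subset of $X_W$, and put $y_i=\w(x_i)$. Then $(\one,y_1,\dots,y_n)$ is a basis of $E_X$. Setting $\one=1$, we view sections of $S^mE_X$ as polynomials of degree at most $m$ in $y$. The connection acts on them through the commuting derivations
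$$D_i=\frac{\partial}{\partial x_i}-x_i^{p-1}\frac{\partial}{\partial y_i}.$$
The derivation $D_i^p$ kills all $x_j$, and all $y_j$ with $j\neq i$. It sends $y_i$ to $-(p-1)!=1$. Therefore
\begin{equation}\label{eqpcurv}
D_i^p=\frac{\partial}{\partial y_i}.
\end{equation}

\subsection{Slopes}
For a vector bundle $V$ on a polarized smooth projective variety over $\kappa$, put $L_{\max}(V)=\lim_j p^{-j}\mu_{\max}(F^{j*}V)$ and $L_{\min}(V)=-L_{\max}(V^*)$. These numbers are additive under tensor products, by \cite{RR84} and \cite[Theorem 2.7]{Lan04}. If $p>m$, then $S^mV$ is a direct summand of $V^{\otimes m}$, and so
\begin{equation}\label{eqsym}
mL_{\min}(V)\le\mu_{\min}(S^mV)\le\mu_{\max}(S^mV)\le mL_{\max}(V).
\end{equation}
The following lemma is standard (compare \cite[\S2]{Lan04}).

\begin{lem}\label{lemconn}
Assume that the cotangent bundle embeds in a direct sum of line bundles of degree at most $e$, where $e\geq0$. Let $V$ be a vector bundle of rank $r$.
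\begin{enumerate}
\item If $V$ has a connection whose nonzero saturated horizontal subsheaves all have slope at most $\lambda$, then $\mu_{\max}(V)\le\lambda+re$.
\item In all cases, $L_{\max}(V)\le\mu_{\max}(V)+re$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(V_i)$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\mu_2>\cdots$. Let $i$ be the first index with $\mu_i-\mu_{i+1}>e$, or the last index if there is none. The linear map $V_i\to(V/V_i)\otimes\Omega$ induced by the connection vanishes for slope reasons. Thus $V_i$ is horizontal, and $\lambda\geq\mu(V_i)\geq\mu_1-re$.

(2) By Cartier descent, horizontal subsheaves of $F^*V$ are pullbacks of subsheaves of $V$. Hence (1) gives $\mu_{\max}(F^*V)\le p\,\mu_{\max}(V)+re$, and we iterate.
\end{proof}

For a vector bundle $V$ on a smooth projective curve, we put
$$\nu(V)=\max_{0\subseteq V'\subseteq V}\ \frac{\deg V'}{\rk V'+1}\ \geq0.$$

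\begin{lem}\label{lemcurve}
Let $Y$ be a complex projective manifold, and let $\Gamma\subseteq Y$ be a smooth connected curve with globally generated normal bundle (the case $\Gamma=Y$ is allowed). For general reductions,
$$L_{\max}(E_Y|_{\Gamma_0})\le p\,\nu(\Omega_Y|_\Gamma)+O(1).$$
\end{lem}

\begin{proof}
Write $\nu=\nu(\Omega_Y|_\Gamma)$. By Lemma \ref{lemconn}, it is enough to show that every nonzero horizontal subbundle $S\subseteq E_Y|_{\Gamma_0}$ has slope at most $p\nu$.

If $\one\in S$, then $S/\OO=F^*V'$ for a subbundle $V'\subseteq\Omega_Y|_{\Gamma_0}$, by Cartier descent. Thus $\mu(S)=p\deg V'/(\rk V'+1)\le p\nu$.

Otherwise $S\cap\OO=0$. Let $z$ be a local coordinate on $\Gamma_W$, and let $\psi=(\nabla_{\partial/\partial z})^p$. This operator preserves $S$. It also takes its values in $\OO$, since it vanishes on $F^*\Omega_Y|_{\Gamma_0}$. Hence $\psi(S)=0$. By \eqref{eqpcurv}, the kernel of $\psi$ on $E_\Gamma$ is $\OO$, so the horizontal map $E_Y|_{\Gamma_0}\to E_\Gamma$ sends $S$ into $\OO$. It follows that $S$ embeds in the Frobenius pullback of the conormal bundle of $\Gamma_0$. The latter embeds in a trivial bundle, so $\mu(S)\le0$.
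\end{proof}

\begin{lem}\label{lemss}
Assume that $K_X$ is ample, and compute slopes with respect to a multiple of $K_X$. For general reductions, $L_{\max}(E_X)-L_{\min}(E_X)=O(1)$.
\end{lem}

\begin{proof}
The bundle $\Omega_X$ is semistable, since $X$ has a K\"ahler--Einstein metric, and the same holds for $\Omega_{X_0}$. By \eqref{eqpcurv}, a nonzero saturated horizontal subsheaf $S\subseteq E_X$ contains $\one$. Then $S/\OO$ is the pullback of a subsheaf of $\Omega_{X_0}$, of some rank $r\le n$, and
$$\mu(S)\le\frac{r}{r+1}\,p\,\mu(\Omega_X)\le\frac n{n+1}\,p\,\mu(\Omega_X)=\mu(E_X).$$
Lemma \ref{lemconn} gives $L_{\max}(E_X)\le\mu(E_X)+O(1)$. Finally, $\mu-L_{\min}\le n(L_{\max}-\mu)$ for every bundle of rank $n+1$.
\end{proof}

\section{Common zeros of the derivatives of a section}\label{sectbase}

\subsection{Statement of the result}
Fix a complex projective manifold $X$ of dimension $n$, a line bundle $L$, and an integer $m\geq1$. Choose a very ample effective divisor $B$ whose complement $U$ carries \'etale coordinates $x_1,\dots,x_n$ and a trivialization of $L$. A section over $U$ has \emph{pole order at most $j$} if it extends to $X$ after twisting by $\OO(jB)$. Let $e$ bound the pole orders of the $x_i$, of the $\partial/\partial x_i$, and of the trivialization of $L$ and its inverse.

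We endow $L^p=F^*L$ with its canonical connection. A section $s$ of $S^mE_X\otimes L^p$ is then a polynomial $s(x,y)\in\OO(U_0)[y]$, and its covariant derivatives are the $D^\alpha s$, for $\alpha\in\mathbb N^n$. The connection is regular on all of $X_0$, so
\begin{equation}\label{eqpole}
D^\alpha s\in H^0\big(X_0,\ S^mE_X\otimes L^p\otimes\OO((e+1)|\alpha|B)\big).
\end{equation}

\begin{prop}\label{propzero}
For every $0<\eta<1$, there is an integer $b$ such that the following holds for general reductions. For each nonzero $s\in H^0(X_0,S^mE_X\otimes L^p)$, there is a divisor $Z_0\in|bB_0|$ such that, for every closed point $x\in U_0\setminus Z_0$ and every $y\in\kappa^n$, we have $(D^\alpha s)(x,y)\neq0$ for some $\alpha$ with $|\alpha|\le\eta p$.
\end{prop}

\subsection{A Wronskian}
Let $R=\binom{m+n}{n}$ be the rank of $S^mE_X$.

\begin{lem}\label{lemwr}
For general reductions and $s\neq0$, the $\OO(U_0)$-module generated by the $D^\alpha s$, $|\alpha|\le R$, contains a nonzero function $\rho\in\OO(U_0)$ of pole order $O(p)$.
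\end{lem}

\begin{proof}
\emph{Step 1. The coefficients of these polynomials have pole order $O(p)$.} Let $t$ be a local equation of $B_W$, and write $x_i=a/t^e$. The product rule gives
$$y_i=t^{-2ep}\big(t^{ep}\,\w(a)-a^p\,\w(t^e)\big),$$
so $y_i$ has pole order at most $2ep$ as a section of $E_X$. Moreover, $\one\wedge y_1\wedge\dots\wedge y_n=F^*(dx_1\wedge\dots\wedge dx_n)$, whose inverse has pole order at most $nep$. By Cramer's rule, the basis dual to $(\one,y_1,\dots,y_n)$ has pole order $O(p)$. The claim now follows from \eqref{eqpole}.
\medskip

\emph{Step 2. We eliminate $y$.} Let $V_j$ be the $\kappa(X_0)$-vector space spanned by the $D^\alpha s$ with $|\alpha|\le j$. These spaces increase and have dimension at most $R$, so $V_j=V_{j+1}$ for some $j\le R$. This $V_j$ is preserved by every $D_i$, hence by every $D_i^p=\partial/\partial y_i$. As $s$ is a nonzero polynomial of degree at most $m<p$, one of its derivatives in $y$ is a nonzero element of $\kappa(X_0)$. Therefore $1\in V_j$.

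Choose a basis of $V_j$ among the $D^\alpha s$, and let $\rho$ be a nonzero maximal minor of its matrix of coefficients. By Cramer's rule, $\rho\cdot1$ is a combination of this basis with coefficients in $\OO(U_0)$. By Step 1, $\rho$ has pole order $O(p)$.
\end{proof}

\subsection{Points of large multiplicity}
The next lemma is the simplest case of Faltings' product argument \cite{Fal91}.

\begin{lem}\label{lemmult}
Let $c>0$ and $0<\eta<1$. There is an integer $b$ such that the following holds for general reductions. If $\rho\in\OO(U_0)$ is nonzero, of pole order at most $cp$, then the points of $U_0$ where $\rho$ has multiplicity larger than $\eta p$ lie on a divisor of $|bB_0|$.
\end{lem}

\begin{proof}
Let $T=\lfloor\eta p/n\rfloor$. For $0\le j\le n$, let $I_j\subseteq\OO(U_0)$ be the ideal generated by the partial derivatives of $\rho$ of order at most $jT$, and let $\Sigma_j$ be its zero set. These generators have pole order at most $c'p$, for some constant $c'$.

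A point $x$ of multiplicity larger than $\eta p$ lies on $\Sigma_n\subseteq\dots\subseteq\Sigma_0$. The $n+1$ numbers $\dim_x\Sigma_j$ lie between $0$ and $n-1$. Hence $x$ lies on a common irreducible component $V$ of $\Sigma_j$ and $\Sigma_{j+1}$, for some $j$.

All derivatives of order at most $T$ of the generators of $I_j$ vanish on such a $V$. Since $T<p$, these generators have multiplicity at least $T$ along $V$. Fix $j$ and $\ell$, and apply the refined B\'ezout inequality \cite[\S12.3]{Ful98} to $\ell$ general linear combinations of the generators. Summing over the common components of codimension $\ell$, we get
$$T^\ell\sum_V\deg_B\overline V\le(c'p)^\ell\,(B^n).$$
The sum of the degrees of all the $\overline V$ is therefore $O(1)$. Each $\overline V$ lies on a hypersurface of degree $\deg_B\overline V$ which does not contain $X_0$. We add up these hypersurfaces and a suitable multiple of $B_0$.
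\end{proof}

\begin{proof}[Proof of Proposition \ref{propzero}]
Take $\rho$ from Lemma \ref{lemwr}, and let $Z_0$ be given by Lemma \ref{lemmult}, applied with $\eta/2$. If $x\in U_0\setminus Z_0$, then $(\partial^\beta\rho)(x)\neq0$ for some $|\beta|\le\eta p/2$, because this order is less than $p$. Now $\partial^\beta\rho=D^\beta\rho$. By the Leibniz rule, this function is an $\OO(U_0)$-linear combination of the $D^\alpha s$ with $|\alpha|\le R+\eta p/2\le\eta p$. These polynomials cannot all vanish at $(x,y)$.
\end{proof}

\section{Degrees of curves and volumes of subvarieties}\label{sectcrit}

Throughout this section, $N$ is an admissible $\mathbb Q$-divisor on $X$, and $0<\epsilon<1$.

\subsection{The inequality along a curve}

\begin{prop}\label{propcurve}
There is a divisor $Z\subseteq X$ with the following property. Let $f:Y\to X$ be a morphism from a projective manifold, and let $\Gamma\subseteq Y$ be a smooth connected curve with globally generated normal bundle. If $f(\Gamma)\not\subseteq Z$, then
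\begin{equation}\label{eqcurve}
(1-\epsilon)\,f^*N\cdot\Gamma\le\nu(\Omega_Y|_\Gamma).
\end{equation}
\end{prop}

\begin{proof}
Let $m$ be given by admissibility, and apply Section \ref{sectbase} with $L=\OO(-mN)$. Choose $\eta$ so small that $\epsilon N-(e+1)\eta B$ is ample, and take $b$ from Proposition \ref{propzero}. Call a triple $(Y,f,\Gamma)$ \emph{bad} if $f(\Gamma)\not\subseteq B$ and \eqref{eqcurve} fails. We will show that some divisor of $|bB|$ contains $f(\Gamma)$ for all bad triples. Its union with $B$ is then the required $Z$.
\medskip

\emph{Step 1. We reduce finitely many bad triples at once.} Suppose that there is no such divisor. As $H^0(X,bB)$ has finite dimension, there are finitely many bad triples $(Y_i,f_i,\Gamma_i)$ for which the restriction map
$$H^0(X,bB)\longrightarrow\bigoplus_iH^0(\Gamma_i,bf_i^*B)$$
is injective. We enlarge $\Lambda$ so that they are defined over it; this does not affect $b$. For general reductions, the map stays injective, and no $\Gamma_{i,0}$ is mapped into $B_0$.

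Take a nonzero section $s$ of $S^mE_X\otimes L^p$, and the divisor $Z_0$ of Proposition \ref{propzero}. By injectivity, one of our triples, say $(Y,f,\Gamma)$, has a closed point $z\in\Gamma_0$ with $x=f(z)\in U_0\setminus Z_0$.
\medskip

\emph{Step 2. We restrict a derivative of $s$.} Choose a linear form $\lambda$ on the fiber of $E_Y$ at $z$, with $\lambda(\one)=1$. Its values on the images of $y_1,\dots,y_n$ define a point $y\in\kappa^n$. There is $\alpha$ with $|\alpha|\le\eta p$ and $(D^\alpha s)(x,y)\neq0$. By \eqref{eqpole}, the image of $D^\alpha s$ is a global section of
$$S^mE_Y|_{\Gamma_0}\otimes f^*\OO\big(-pmN+(e+1)|\alpha|B\big).$$
It is nonzero, as we see by evaluating it with $\lambda$ at $z$. Thus this bundle has $\mu_{\max}\geq0$. Using \eqref{eqsym} and Lemma \ref{lemcurve}, and dividing by $pm$, we obtain
$$f^*\big(N-(e+1)\eta B\big)\cdot\Gamma\le\nu(\Omega_Y|_\Gamma)+O(1/p).$$
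The left side is at least $(1-\epsilon)f^*N\cdot\Gamma$. Since our list of bad triples is finite, this is a contradiction for large $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thmcrit}}
Let $Z$ be as in Proposition \ref{propcurve}, and write $N'=(1-\epsilon)N$. We use the same letter for pullbacks of this divisor.
\medskip

\emph{Step 1. Curves.} Let $C\not\subseteq Z$ be an irreducible curve, and take for $Y=\Gamma$ its normalization. We get $0<N'\cdot C\le\max(0,g(C)-1)$. Hence $g(C)\geq2$ and $2g(C)-2\geq2N'\cdot C$, which is the case $k=1$.
\medskip

\emph{Step 2. Subvarieties $Y\not\subseteq Z$ of dimension $k\geq2$ are of general type.} By Step 1, $Y$ is not uniruled, so $K_{\widetilde Y}$ is pseudo-effective \cite{BDPP13}. For rational $t>0$, choose $\Delta\sim_{\mathbb Q}tN$ such that $(\widetilde Y,\Delta)$ is klt. The divisor $K_{\widetilde Y}+\Delta$ is big, so the pair has a log canonical model $Y_t$ \cite{BCHM10}. Let $P$ be its ample log canonical divisor. We have $P^k=\vol(K_{\widetilde Y}+tN)$.

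Let $\Gamma\subseteq Y_t$ be a general complete intersection of $k-1$ large multiples of $P$. It lies in the smooth open subset where $Y_t$ is isomorphic to an open subset of $\widetilde Y$, so we may view it in $\widetilde Y$. Its normal bundle is globally generated, and its image is not contained in $Z$. By Miyaoka's generic semipositivity theorem for non-uniruled normal varieties \cite{Miy87}, $\Omega_{\widetilde Y}|_\Gamma$ is nef. All its subbundles then have degree at most $K_{\widetilde Y}\cdot\Gamma\le P\cdot\Gamma$, and so $\nu(\Omega_{\widetilde Y}|_\Gamma)\le\frac12P\cdot\Gamma$.

On a common resolution, \eqref{eqcurve} and the Khovanskii--Teissier inequality give
$$\tfrac12P^k\geq N'\cdot P^{k-1}\geq(N'^k\cdot Y)^{\frac1k}(P^k)^{1-\frac1k}.$$
Thus $\vol(K_{\widetilde Y}+tN)\geq2^k(N'^k\cdot Y)$. Letting $t\to0$, we see that $K_{\widetilde Y}$ is big.
\medskip

\emph{Step 3. The sharp constant.} We can now repeat the argument with $t=0$, on the canonical model of $\widetilde Y$. Its tangent sheaf is semistable with respect to $P$ \cite[Theorem A]{Gue16}, so $\Omega_{\widetilde Y}|_\Gamma$ is semistable by the restriction theorem \cite{Fle84}. Therefore
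$$\nu(\Omega_{\widetilde Y}|_\Gamma)\le\max_{0\le r\le k}\frac{r}{k(r+1)}\,P\cdot\Gamma=\frac{P\cdot\Gamma}{k+1}.$$
The computation of Step 2 now gives $\vol(K_{\widetilde Y})=P^k\geq(k+1)^k(N'^k\cdot Y)$. \qed

\section{Morse inequalities. Proof of the main theorems}\label{sectmorse}

In this section, $H$ is a very ample divisor on $X$, and $V(j)$ stands for $V\otimes\OO(jH)$.

\subsection{A vanishing lemma}

\begin{lem}[compare \cite{Ara04}]\label{lemvan}
Let $G$ be an ample $\mathbb Q$-twisted vector bundle, and let $M$ be a line bundle on $X$. If $m$ is large and divisible, then for general reductions
$$H^i(X_0,F^*S^mG\otimes M(j))=0\qquad(i>0,\ j\geq0).$$
\end{lem}

\begin{proof}
By \cite[Corollary 3.2]{Ara04}, there is an integer $r_0$, depending only on $(X,H)$, such that every $\ell$-regular sheaf has a left resolution whose $i$-th term is a direct sum of copies of $\OO(-\ell-ir_0)$. For large $m$, Serre vanishing on $\mathbb P(G)$ shows that $S^mG$ is $(-nr_0-1)$-regular. The terms of index $0,\dots,n$ of its resolution are then sums of positive powers of $\OO(1)$.

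This part of the resolution stays exact after reduction and pullback by $F$. After twisting by $M(j)$, its terms become sums of bundles $M(j')$ with $j'\geq p$. These have no higher cohomology for large $p$, by Serre vanishing on the model over $\Lambda$. The lemma follows by shifting dimensions.
\end{proof}

\subsection{The nef case}

\begin{proof}[Proof of Theorem \ref{thmnef}]
After rescaling $A$, $t$ and $u$, we may assume that $A=H$. We increase $t$ and $u$ slightly, so that they are rational, $G$ is ample, and the hypothesis still holds. By Theorem \ref{thmcrit}, it is enough to show that $tH$ is now admissible.

Fix $m$ large and divisible, and put $V=S^mE_X(pmu)$. This bundle has a filtration with graded bundle $F^*S^mG$. By Lemma \ref{lemvan}, $V$ and $V(-1)$ have no higher cohomology. Neither does $V|_D$, for a smooth divisor $D\in|H|$. The Riemann--Roch theorem gives
\begin{align*}
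h^0(V)&=p^n\ch_n(S^mG)+O(p^{n-1}),\\
h^0(V|_D)&=p^{n-1}\ch_{n-1}(S^mG)\cdot H+O(p^{n-2}).
\end{align*}
For $j\geq0$, we have $h^0(V(-j))-h^0(V(-j-1))\le h^0(V(-j)|_D)\le h^0(V|_D)$. Summing over $0\le j<pm(t+u)$, we get
$$h^0\big(S^mE_X(-pmt)\big)\geq p^n\Big(\ch_n(S^mG)-m(t+u)\ch_{n-1}(S^mG)\cdot H\Big)-O(p^{n-1}).$$
As $G$ has rank $n+1$, the class $\ch_j(S^mG)$ equals $\frac{m^{n+j}}{(n+j)!}s_j(G)$, up to terms of lower order in $m$. The coefficient of $p^n$ above is therefore asymptotic to
$$\frac{m^{2n}}{(2n)!}\Big(s_n(G)-2n(t+u)\,s_{n-1}(G)\cdot H\Big),$$
which is positive. Hence $tH$ is admissible.
\end{proof}

\begin{proof}[Proof of the corollary on complete intersections]
Let $H$ be the hyperplane class. The bundle $\Omega_X(2)$ is globally generated, so we can take $A=H$ and $u=2$. We have $s(\Omega_X)=(1+dH)^c(1+H)^{-(n+c+1)}$. Hence $s_j(G)$ equals $\binom cjd^jH^j$, up to terms of lower order in $d$. Theorem \ref{thmnef} thus applies with
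$$t=\frac{(c-n+1)\,d}{2n^2}-t_0,$$
where $t_0$ depends only on $n$ and $c$. Since $2(c-n+1)>c$, we have $4n^2t\geq cd$ for large $d$. Outside a proper algebraic subset, we get $K_X\cdot C\le cd\,H\cdot C\le4n^2(g(C)-1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmMY}}
Write $\delta=\delta(X)$. We will take $C_n\geq1$, so we may assume that $\delta\le1$. There is an integer $a\geq1$, depending only on $n$, such that $H=aK_X$ is very ample \cite{Dem96}. Put $d=H^n$. The letter $C$ denotes constants which depend only on $n$, and which may change from line to line.

We fix $m$ large and divisible. Let $q=pm$, let $R=\rk S^mE_X$, and put
$$\WW=S^mE_X\otimes\OO\Big(-\frac q{n+1}K_X\Big),$$
so that $c_1(\WW)=0$. Given a general reduction, we choose a flag
$$X^1\subseteq X^2\subseteq\dots\subseteq X^n=X_0,\qquad\dim X^j=j,$$
by taking successive general hyperplane sections. All the $X^j$ are smooth and connected.
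\medskip

\emph{Step 1. Chern classes.} The discriminant $\Delta(E_X)=2(n+1)c_2(E_X)-nc_1(E_X)^2$ satisfies, by \eqref{eqext},
\begin{equation}\label{eqdisc}
0\le\Delta(E_X)\cdot H^{n-2}=p^2\delta d/a^2\le p^2\delta d.
\end{equation}
Let $\xi_0,\dots,\xi_n$ be the Chern roots of $E_X$, shifted so that their sum is zero. Then $\sum\xi_i^2=-\Delta(E_X)/(n+1)$. The Chern roots of $\WW$ are the $\sum l_i\xi_i$ with $|l|=m$. By symmetry, $\ch_2(\WW)=\frac14\sum_l(l_0-l_1)^2\cdot\sum_i\xi_i^2$, and so
\begin{equation}\label{eqch2}
\ch_2(\WW)\cdot H^{n-2}\geq-Rd\,\delta q^2.
\end{equation}

\emph{Step 2. Slopes on the curve $X^1$.} Let $w_j=(L_{\max}-L_{\min})(E_X|_{X^j})$, computed with respect to $H$. By Lemma \ref{lemss}, $w_n=O(1)$.

We use Langer's restriction theorem \cite[Theorem 3.1]{Lan04}. Let $V$ be a bundle of rank $r$ on $X^j$, with $j\geq2$. Suppose that its restriction to a general hyperplane section is not semistable, and let $r_i$ and $\mu_i$ be the ranks and slopes of its Harder--Narasimhan factors. The theorem states that
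$$\sum_{i<i'}r_ir_{i'}(\mu_i-\mu_{i'})^2\le d\,\Delta(V)\cdot H^{j-2}+r^2\big(L_{\max}(V)-\mu(V)\big)\big(\mu(V)-L_{\min}(V)\big).$$
With \eqref{eqdisc}, it gives
$$(\mu_{\max}-\mu_{\min})(E_X|_{X^{j-1}})\le pd\sqrt\delta+(n+1)w_j.$$

Since $\Omega_{X^j}(2)$ is globally generated, the bundle $\Omega_{X^j}=(\Lambda^{j-1}\Omega_{X^j})^*\otimes K_{X^j}$ embeds in a sum of copies of $K_{X^j}(2j-2)$, whose degree is $O(1)$. We can therefore apply Lemma \ref{lemconn}(2) to each restriction of $E_X$ and to its dual. This yields $w_{j-1}\le pd\sqrt\delta+(n+1)w_j+O(1)$, and hence $w_1\le Cpd\sqrt\delta+O(1)$.

By \eqref{eqsym}, all the slopes of $\WW|_{X^1}$ lie in $[-\beta d,\beta d]$, where
$$\beta=C\sqrt\delta\,q+O(1).$$

\emph{Step 3. We bound $h^1$ on the surface $X^2$.} Let $t$ be an integer with $|t|\le2nq$. A bundle $V$ on a curve has no section if $\mu_{\max}(V)<0$, and at most $(\mu_{\max}(V)+1)\rk V$ independent sections otherwise. Restricting to $X^1$ and summing over the twists, we get
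$$h^0(X^2,\WW(t))\le\sum_{t'\le t}h^0(X^1,\WW(t'))\le\tfrac12Rd\,(t+\beta)_+^2+O(q).$$
By Serre duality, the same argument gives
$$h^2(X^2,\WW(t))\le\tfrac12Rd\,(-t+\beta)_+^2+O(q).$$
By Riemann--Roch and \eqref{eqch2}, we have $\chi(X^2,\WW(t))\geq Rd\,(\frac12t^2-\delta q^2)-O(q)$. Therefore
\begin{equation}\label{eqh1surf}
h^1(X^2,\WW(t))\le Rd\,\big(|t|\beta+\beta^2+\delta q^2\big)+O(q)\le CRd\sqrt\delta\,q^2+O(q).
\end{equation}

\emph{Step 4. We bound $h^1$ on every $X^j$.} The bundle
$$T_X(2n)=\Lambda^{n-1}(\Omega_X(2))\otimes\OO(2H-K_X)$$
is ample. So is $G=(\OO_X\oplus T_X)\langle2nH+\frac1{n+1}K_X\rangle$. Since $p>m$, the bundle $\WW^*(2nq)$ has a filtration with graded bundle $F^*S^mG$. By Lemma \ref{lemvan} and Serre duality, $H^i(X_0,\WW(-t))=0$ for $i<n$ and $t\geq2nq$. Going down the flag, we get $H^i(X^j,\WW(-t))=0$ for $i<j$ and $t\geq2nq$.

In particular, $h^1(X^j,\WW(-2nq))=0$ for $j\geq2$. We also have
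$$h^1(X^j,\WW(t))\le h^1(X^j,\WW(t-1))+h^1(X^{j-1},\WW(t)).$$
Starting from \eqref{eqh1surf}, an induction on $j$ gives
\begin{equation}\label{eqh1}
h^1(X^j,\WW(t))\le CRd\sqrt\delta\,q^j+O(q^{j-1})\qquad(2\le j\le n,\ |t|\le2nq).
\end{equation}

\emph{Step 5. The Morse inequality.} Let $\varphi_j(t)=(h^0-h^1)(X^j,\WW(t))$. By the long exact sequence, $h^0-h^1$ is superadditive on short exact sequences, so $\varphi_j(t)\geq\varphi_j(t-1)+\varphi_{j-1}(t)$. For $t\geq0$ and $j\geq2$, it follows that
$$\varphi_j(t)\geq-h^1(X^j,\WW)+\sum_{t'=1}^t\varphi_{j-1}(t').$$
On the curve, Riemann--Roch gives $\varphi_1(t)=Rdt+O(1)$. By induction and \eqref{eqh1}, we obtain for $0\le t\le q$
\begin{equation}\label{eqfinal}
h^0(X_0,\WW(t))\geq\varphi_n(t)\geq Rd\Big(\frac{t^n}{n!}-C\sqrt\delta\,q^n\Big)-O(q^{n-1}).
\end{equation}

\emph{Step 6. Conclusion.} Put $C_n=\max\big(1,a(n!\,C)^{1/n}\big)$, where $C$ is the constant in \eqref{eqfinal}. Given $\gamma$ as in the theorem, choose a rational number $\tau$ such that
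$$C_n\,\delta^{\frac1{2n}}<a\tau<\frac1{n+1}-\gamma.$$
Then $0<\tau<1$ and $\tau^n/n!>C\sqrt\delta$. We may assume that $\tau m$ is an integer. By \eqref{eqfinal}, $\WW(\tau q)$ has a nonzero section for general reductions. This means that $N=(\frac1{n+1}-a\tau)K_X$ is admissible. Since $\frac1{n+1}-a\tau>\gamma$, Theorem \ref{thmcrit} applied with a small $\epsilon$ completes the proof. \qed

\begin{rem}
For a surface with $K_X$ ample and $c_1^2>c_2$, the method recovers Miyaoka's coefficient exactly. Let $0<t<1/3$ be rational. By Lemma \ref{lemss} and Serre duality, $S^mE_X\otimes\OO(-pmtK_X)$ has no $H^2$ for large $p$. The leading term of its Euler characteristic is
$$\frac{p^2m^4}{24}\big((1-4t+6t^2)\,c_1^2-c_2\big).$$
Hence $tK_X$ is admissible for $t$ below the smaller root of this polynomial. The inverse of that root is the number in \eqref{eqMiy}.
\end{rem}

\end{document}
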